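\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[centering]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Wob}{\operatorname{Wob}}
\newcommand{\Fsf}{\mathsf{F}}
\newcommand{\Clin}{\mathcal{C}(\mathrm{lin})}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{lem}[defin]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[defin]{Remark}

\begin{document}

\title{Finitely presented groups with actions of subquadratic growth}
\author{Claude}
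\date{Autonomous unpublished manuscript}

\begin{abstract}
The growth of an action of a finitely generated group records the size of the largest ball of radius $n$ in its Schreier graph. We determine which finitely presented groups have a faithful action of linear growth: they are exactly those that virtually embed in the direct product of a right-angled Artin group and a Houghton group. For every other finitely presented group, all faithful actions have at least quadratic growth, and this bound is sharp. If the group is residually finite or virtually torsion-free, the Houghton factor can be omitted, so that growth of actions characterises virtual specialness. As applications, we decide when a free product of finitely presented groups has a faithful action of linear growth, and we identify the finitely presented subgroups of the topological full group of the full shift.
\end{abstract}

\maketitle

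\section{Introduction}

Consider a group $G$ with a finite symmetric generating set $S$, acting on the right on a set $X$, with any number of orbits. Joining $x$ to $xs$ for all $x\in X$ and $s\in S$ produces the Schreier graph $\Gamma(G,X)$. The \textbf{growth} of the action is
\[\vol_{G,X}(n)=\max_{x\in X}|x\cdot (S\cup\{1\})^n|.\]
As usual, $f\preccurlyeq g$ means that $f(n)\le Cg(Cn)$ for some constant $C$ and all $n\ge 1$. Comparisons of this kind are insensitive to the choice of $S$.

\begin{defin}
The action of $G$ on $X$ has \textbf{linear growth} if $\vol_{G,X}(n)\preccurlyeq n$. It has \textbf{subquadratic growth} if $\liminf_{n\to\infty}\vol_{G,X}(n)/n^2=0$.
\end{defin}

Following \cite{LMS,LM-solv}, we write $\Clin$ for the class of finitely generated groups with a faithful action of linear growth, and we say that $G$ has a \textbf{Schreier growth gap} $f(n)$ when $\vol_{G,X}\succcurlyeq f$ for all faithful $G$-sets $X$. Having a Schreier growth gap $n^2$ is thus the same as having no faithful action of subquadratic growth.

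A group whose Cayley graph has subquadratic growth is virtually cyclic. Nothing of the sort holds for Schreier graphs. The class $\Clin$ contains every finitely generated subgroup of the \textbf{wobbling group} $\Wob(\Z)$, the group of permutations of $\Z$ of bounded displacement. Among its members are lamplighter groups, the Grigorchuk group \cite{BG}, the finitely generated subgroups of topological full groups of $\Z$-actions, and Nekrashevych's simple groups of intermediate growth \cite{Nek}.

Finitely presented examples are harder to come by, and two sources stand out. The first is Salo's theorem that right-angled Artin groups belong to $\Clin$ \cite{Salo}. (All right-angled Artin groups in this paper are finitely generated.) It follows that $\Clin$ contains the finitely generated groups that are \textbf{virtually special}, by which we mean that a subgroup of finite index embeds in a right-angled Artin group. By the work of Haglund--Wise \cite{HW} and Agol \cite{Agol}, this is a very large class. The second source is the family of \textbf{Houghton groups}. The group $H_r$ consists of the permutations $g$ of $\{1,\ldots,r\}\times\N$ for which there are integers $t_1,\ldots,t_r$, necessarily of sum zero, such that $(i,n)g=(i,n+t_i)$ for all large $n$. It is finitely presented for $r\ge 3$ \cite{Brown}, and it is neither residually finite nor virtually torsion-free.

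In the opposite direction, Schreier growth gaps have been proved for particular families of groups. Apart from groups with property (T), these include branch groups \cite{LM-comm} and several classes of solvable groups \cite{LM-solv}. For instance, Le Boudec and Matte Bon showed that a finitely presented metabelian group has a gap $n^2$ unless it is virtually abelian \cite{LM-solv}. With Salo, they studied the stability of $\Clin$ under free products, and proved a gap $n^2$ for non-trivial free products having a Houghton group as a factor \cite{LMS}. These proofs go through an analysis of the confined subgroups of the group at hand.

\subsection{The main results}

We show that the two sources above account for all finitely presented groups in $\Clin$, and that all remaining finitely presented groups have a quadratic gap.

\begin{thm}\label{t-main}
For a finitely presented group $G$, the following are equivalent:
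\begin{enumerate}[label=(\roman*)]
\item\label{m-sub} $G$ has a faithful action of subquadratic growth;
\item\label{m-lin} $G$ has a faithful action of linear growth;
\item\label{m-wob} $G$ embeds in $\Wob(\Z)$;
\item\label{m-emb} a finite index subgroup of $G$ embeds in $A\times H_r$, for some right-angled Artin group $A$ and some $r$.
\end{enumerate}
In particular every finitely presented group either belongs to $\Clin$ or has a Schreier growth gap $n^2$.
\end{thm}

The exponent $2$ cannot be improved: the finitely presented group $H_3\ast\Z$ has a faithful action of quadratic growth and does not belong to $\Clin$ \cite{LMS}. Finite presentability cannot be dropped either. The Grigorchuk group satisfies \ref{m-lin} but not \ref{m-emb}. The Hanoi Towers group on three pegs satisfies \ref{m-sub} but not \ref{m-lin}, since its action on the boundary of the ternary tree has growth $n^{\log_2 3}$ \cite{GS}, and no faithful action of a finitely generated branch group grows more slowly than the boundary action \cite{LM-comm}.

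Our second result tells when the Houghton factor is superfluous.

\begin{thm}\label{t-special}
Let $G$ be a finitely presented group with a faithful action of subquadratic growth. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item\label{s-vs} $G$ is virtually special;
\item\label{s-rf} $G$ is residually finite;
\item\label{s-tf} $G$ is virtually torsion-free;
\item\label{s-lf} every locally finite normal subgroup of $G$ is finite.
\end{enumerate}
\end{thm}

Thus \emph{a torsion-free finitely presented group is virtually special if and only if it has a faithful action of linear growth}. This is a converse to Salo's theorem. It is also a criterion for virtual specialness that involves neither cube complexes nor any separability assumption.

Combining the two theorems, we solve the stability problem of \cite{LMS} for linear growth in the finitely presented case.

\begin{cor}\label{c-free}
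Let $G$ be a finitely presented group that is not virtually special. Then $G\ast H$ has a Schreier growth gap $n^2$ whenever $H$ is finitely generated and non-trivial. A free product of two non-trivial finitely presented groups belongs to $\Clin$ if and only if both factors are virtually special.
\end{cor}

Taking $G=H_r$ with $r\ge 3$ gives back the corresponding cases of \cite[Theorem 1.5]{LMS}.

Let $\sigma$ be the shift on $\{0,1\}^\Z$, and let $\Fsf(\sigma)$ be its topological full group, that is, the group of homeomorphisms that agree locally with powers of $\sigma$. Salo proved that all virtually special groups embed in $\Fsf(\sigma)$ \cite{Salo}. It turns out that it has no other finitely presented subgroups.

\begin{cor}\label{c-shift}
A finitely presented group embeds in $\Fsf(\sigma)$ if and only if it is virtually special.
\end{cor}

Finally, every obstruction to virtual specialness becomes a potential source of Schreier growth gaps. Here is a sample.

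\begin{cor}\label{c-examples}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item A finitely presented group has a Schreier growth gap $n^2$ if its word problem is unsolvable, or if it is torsion-free and not linear over $\Z$.
\item A hyperbolic group belongs to $\Clin$ if it is virtually special, and has a Schreier growth gap $n^2$ otherwise.
\item The fundamental group of a closed aspherical $3$-manifold belongs to $\Clin$ if the manifold carries a Riemannian metric of non-positive curvature, and has a Schreier growth gap $n^2$ otherwise.
\end{enumerate}
\end{cor}

Some other recent works relate the shape of Schreier graphs to the structure of the acting group. Azuelos \cite{Azuelos} obtains virtual fibrations from multi-ended Schreier graphs of linear growth under a hypothesis on double cosets, and Houghton groups appear there to show that this hypothesis is needed. Benli and \"Ozdemir \cite{BO} use subshifts of finite type to find free subgroups in finitely presented covers of commutator subgroups of topological full groups of minimal subshifts. The finitely generated subgroups of Thompson's group $V$ are characterised in terms of Schreier graphs in \cite{BDPR}.

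\subsection{Outline of the proof of Theorem \ref{t-main}}

The substance of the theorem is that \ref{m-sub} implies \ref{m-emb}. We write $G$ as the fundamental group of a finite $2$-complex $K$, and regard a faithful action of subquadratic growth as a cover $Y\to K$. The argument has three steps.

In Section \ref{s-pieces} we cut $Y$ into pieces of bounded size along disjoint compact walls, which are tracks in the sense of Dunwoody \cite{Dun}. This is a first use of subquadratic growth, and follows Papasoglu \cite{Pap}. We then try to reassemble copies of the pieces into a finite cover of $K$. This amounts to solving a system of linear matching equations, as in normal surface theory or in Bowen's work on periodic approximations \cite{Bowen}. By linear programming duality, the pieces that occur in no solution are sources of a bounded flow without sinks (compare \cite{BW}). A second use of subquadratic growth shows that they form no long chains. Hence, after replacing $K$ by a finite cover, all pieces outside a very sparse family embed in $K$.

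In Section \ref{s-coxeter} we define a homomorphism $\rho$ from $G$ to a right-angled Coxeter group. It is modelled on the one that Haglund and Wise associate with a special cube complex \cite{HW}. We let the Coxeter group act on the set of embedded pieces, in the spirit of their canonical completion, and deduce that the elements of $N=\ker\rho$ only move points close to the non-embedded pieces. It follows that $N$ is locally finite. For torsion-free groups the proof ends here.

In Section \ref{s-houghton} we study the components of $Y$ on which $N$ acts non-trivially. A wall of such a component that embeds in $K$ defines a splitting of $G$, and the presence of $N$ forces this splitting to be trivial or an ascending HNN extension. This idea goes back to Bieri and Strebel \cite{BS}. We deduce that each such wall cuts off either a finite set or a periodic ray. The components in question therefore consist of a core of bounded size with finitely many rays attached, and this produces the Houghton group. The proofs of all the statements above are completed in Section \ref{s-proofs}.

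\section{Cutting a cover into pieces}\label{s-pieces}

\subsection{Preliminaries on graphs}

The graphs in this subsection have bounded degree. They may have multiple edges and need not be connected. We write $B(x,n)$ and $S(x,n)$ for balls and spheres, and $\vol_\Gamma(n)$ for the largest number of vertices in a ball of radius $n$ of $\Gamma$. The graph $\Gamma$ is \textbf{subquadratic} if $\liminf\vol_\Gamma(n)/n^2=0$. Since $\vol_\Gamma$ is non-decreasing, we then have $\liminf\vol_\Gamma(Cn)/n^2=0$ for every integer $C\ge 1$.

Let $D$ be a set of vertices and $R\ge 1$. Two points of $D$ lie in the same \textbf{$R$-component} of $D$ if they are joined by a finite sequence in $D$ whose consecutive terms are at distance at most $R$.

\begin{defin}
The set $D$ is \textbf{scattered} if for every $R$ the $R$-components of $D$ have uniformly bounded cardinality.
\end{defin}

A map from the vertices of a graph $\Gamma'$ to those of $\Gamma$ is \textbf{regular} if it is Lipschitz and its fibres have bounded cardinality. Under such a map, preimages of scattered sets are scattered. Moreover $\vol_{\Gamma'}\preccurlyeq\vol_\Gamma$, so $\Gamma'$ is subquadratic if $\Gamma$ is.

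A \textbf{colouring} of a graph is a map from its vertices to $\{0,1\}$. Its \textbf{monochromatic components} are the connected components of the two subgraphs induced by the colours. The colouring is \textbf{bounded} if they have uniformly bounded cardinality. The next lemma is a version of Papasoglu's theorem that graphs of subquadratic growth have asymptotic dimension at most one \cite{Pap}. We include the argument because we control the growth only along a sequence of scales.

\begin{lem}\label{l-colouring}
Every subquadratic graph $\Gamma$ has a bounded colouring.
\end{lem}

\begin{proof}
Choose $m\ge 1$ with $\vol_\Gamma(2m)\le m^2$. We find a colouring whose monochromatic components have at most $m^2$ vertices. The inequality $\vol_\Gamma(2m)\le m^2$ passes to subgraphs, so by compactness we may assume that $\Gamma$ is finite.

Call a set of vertices $Z$ separating if each component of $\Gamma\setminus Z$ has at most $m^2$ vertices, and let $Z$ be a separating set of minimal cardinality. Let $x\in Z$. There is $r$ with $m<r\le 2m$ and $|S(x,r)|\le m$. The set $Z'=(Z\setminus B(x,r))\cup S(x,r)$ is separating, because a component of $\Gamma\setminus Z'$ lies either in $B(x,r)$ or in a component of $\Gamma\setminus Z$. By minimality, $|Z\cap B(x,r)|\le|S(x,r)|\le m$. If the component of $x$ in the subgraph induced on $Z$ had more than $m$ vertices, then $m+1$ of them would lie in $B(x,m)$, which is impossible. So the indicator function of $Z$ is the required colouring.
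\end{proof}

A \textbf{flow} is a real function $\theta$ on oriented edges that changes sign when the orientation is reversed. Its divergence $\dv\theta(x)$ is the sum of its values on the edges issuing from $x$.

\begin{lem}\label{l-flow}
Let $\theta$ be a bounded flow on a subquadratic graph $\Gamma$, with $\dv\theta\ge 0$ at every vertex. Then $D=\{x\colon\dv\theta(x)\ge 1\}$ is scattered.
\end{lem}

\begin{proof}
The sum of $\dv\theta$ over $B(x,r)$ is the total flow leaving this ball. Hence $|D\cap B(x,r)|\le C|S(x,r)|$, with $C$ independent of $x$ and $r$. Averaging over $m<r\le 2m$, we obtain
\[|D\cap B(x,m)|\le C\vol_\Gamma(2m)/m.\]
Given $R$, choose $m$ for which the right-hand side is at most $m/R$, and set $k=\lfloor m/R\rfloor$. If the $R$-component of some $x\in D$ had at least $k+1$ points, then $k+1$ of them would be within distance $kR\le m$ of $x$. This contradicts $k+1>m/R$.
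\end{proof}

\subsection{Pieces and walls}

From now on $K$ is a finite connected simplicial complex of dimension at most $2$, with a base vertex $o$, and $G=\pi_1(K,o)$. Every finitely presented group is of this form. Every $G$-set $X$ is the fibre $p^{-1}(o)$ of a cover $p\colon Y\to K$, possibly disconnected: the point $xg$ is the endpoint of the lift at $x$ of a loop representing $g$. We give $Y$ the lifted simplicial structure, and measure distances between vertices in its $1$-skeleton $Y^{(1)}$. Collapsing the lifts of a spanning tree of $K$ gives a regular map $Y^{(1)}\to\Gamma(G,X)$. So $Y^{(1)}$ is subquadratic if the action has subquadratic growth.

By a colouring of $Y$ we mean a colouring $c$ of $Y^{(1)}$. We extend it to a map $c\colon Y\to[0,1]$ that is affine on each simplex.

\begin{defin}
A \textbf{piece} of colour $0$ is a connected component of $\{c<1\}$, and a piece of colour $1$ is a connected component of $\{c>0\}$. A \textbf{wall} is a connected component of $\{c=1/2\}$.
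\end{defin}

A piece is the union of the open stars of the vertices of a monochromatic component. In particular each vertex $y$ belongs to exactly one piece, denoted $P(y)$.

A wall is a graph. Its vertices are midpoints of bichromatic edges, and it crosses each triangle that it meets along a single segment. A bichromatic simplex is the join of a face of colour $0$ and a face of colour $1$. The join coordinates identify $\{0<c<1\}$ with $\{c=1/2\}\times(0,1)$, the second coordinate being $c$. Thus each wall $w$ lies in a component $\widehat w\cong w\times(0,1)$ of $\{0<c<1\}$, called its \textbf{collar}. The collar is the union of the open simplices that meet $w$. It is contained in one piece of each colour, and is disjoint from all other pieces.

The \textbf{dual graph} $\Delta$ has the pieces as vertices and the walls as edges, each wall joining the two pieces that contain it. Suppose that the colouring is bounded. Then walls are compact and $\Delta$ has bounded degree. The map $y\mapsto P(y)$ is a regular map $Y^{(1)}\to\Delta$, and choosing a vertex in each piece gives a regular map $\Delta\to Y^{(1)}$.

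\begin{defin}
A piece is \textbf{embedded} if $p$ is injective on it. A wall is \textbf{embedded} if $p$ is injective on its collar. A colouring of $Y$ is \textbf{tame} if it is bounded and the set of vertices $y$ such that $P(y)$ is not embedded is scattered.
\end{defin}

Note that every wall contained in an embedded piece is embedded.

\subsection{Embedding the pieces}

\begin{prop}\label{p-tame}
Let $X$ be a $G$-set of subquadratic growth. Then there is a finite index normal subgroup $G_0$ of $G$, corresponding to a finite cover $K_0$ of $K$, such that the cover of $K_0$ associated with the $G_0$-set $X$ has a tame colouring.
\end{prop}

\begin{proof}
Let $p\colon Y\to K$ be the cover with fibre $X$, and let $c$ be a bounded colouring of $Y$ (Lemma \ref{l-colouring}). Say that two pieces, or two collars, have the same \emph{type} if there is a homeomorphism between them that commutes with $p$ and $c$. The closure of a piece is a coloured complex of bounded size with a simplicial map to $K$. So there are finitely many types of pieces, and hence finitely many types of collars. Let $V$ be the $\Q$-vector space with basis the types of collars, and let $[w]\in V$ be the type of $\widehat w$. For a piece $P$ of colour $i$, set
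\[\partial P=(-1)^i\sum_{w\subset P}[w]\in V,\]
the sum being over the walls contained in $P$. This vector depends only on the type of $P$. Let $P_1,\ldots,P_k$ represent the types of pieces. Call the type of $P_j$ \emph{balanced} if the equation
\begin{equation}\label{e-matching}
n_1\partial P_1+\cdots+n_k\partial P_k=0
\end{equation}
has a solution in non-negative integers with $n_j>0$.

\emph{Step 1: the pieces of unbalanced type form a scattered subset of $\Delta$.} If the type of $P_j$ is not balanced, then $-\partial P_j$ is not a non-negative rational combination of $\partial P_1,\ldots,\partial P_k$. By Farkas' lemma, there is a linear form on $V$ that is non-negative on all these vectors and positive on $\partial P_j$. Adding suitable multiples of these forms, we get a linear form $\phi$ such that $\phi(\partial P)\ge 0$ for every piece $P$, and $\phi(\partial P)\ge 1$ for every piece of unbalanced type. Define a flow on $\Delta$ by giving the value $\phi([w])$ to the edge $w$, oriented from colour $0$ to colour $1$. This flow is bounded, and its divergence at $P$ is $\phi(\partial P)$. Since $\Delta$ is subquadratic, Lemma \ref{l-flow} applies.

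\emph{Step 2: some finite cover of $K$ contains a copy of every piece of balanced type.} Adding solutions of \eqref{e-matching}, we find one in which $n_j>0$ for all balanced types. Take $n_j$ disjoint copies of $P_j$ for each $j$. By \eqref{e-matching}, each type of collar occurs as many times in the copies of colour $0$ as in the copies of colour $1$. Match these occurrences, and identify matched collars by homeomorphisms commuting with $p$ and $c$. We obtain a space $Z$ with maps $q\colon Z\to K$ and $c\colon Z\to[0,1]$. Each collar is glued exactly once, to a collar in a copy of the other colour, so every copy embeds in $Z$ as an open subset.

Let us check that $q$ is a finite cover. Fix a vertex $v$ of $K$. The copies contain finitely many vertices above $v$, and the open star of each of them is mapped homeomorphically onto the open star of $v$. The gluing maps send open simplices to open simplices. Consider an open simplex $\alpha$ of $Z$ whose image has $v$ as a vertex. The affine function $c|_\alpha$ assigns a colour $i$ to $v$. Then $\alpha$ lies in exactly one copy of colour $i$, and within this copy it lies in the star of exactly one vertex above $v$. It does not lie in the star of a vertex of colour $1-i$ above $v$. So the stars of the vertices above $v$ partition the preimage of the open star of $v$. Since open stars cover $K$, the map $q$ is a finite cover.

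\emph{Step 3: conclusion.} Let $G_0$ be the kernel of the action of $G$ on $q^{-1}(o)$, and let $K_0\to K$ be the corresponding connected cover. The cover of $K_0$ associated with the $G_0$-set $X$ is the fibre product $Y_0=Y\times_KK_0$. Pull back $c$ along the finite cover $Y_0\to Y$. The resulting colouring is bounded, and its pieces are the components of the spaces $P\times_KK_0$, where $P$ is a piece of $Y$.

If $P$ has balanced type, then $P\times_KK_0$ embeds over $K_0$ in $Z\times_KK_0$, which is a trivial cover of $K_0$ by the choice of $G_0$. So each component of $P\times_KK_0$ maps injectively to $K_0$. Therefore the regular map $Y_0^{(1)}\to Y^{(1)}\to\Delta$ sends all vertices of non-embedded pieces of $Y_0$ into the scattered set of Step 1, and the colouring of $Y_0$ is tame.
\end{proof}

\section{The right-angled factor}\label{s-coxeter}

\subsection{A homomorphism to a Coxeter group}

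A \textbf{cut} of $K$ is a non-empty set $\tau$ of edges such that each triangle of $K$ has either zero or two sides in $\tau$. There are finitely many cuts. Let $W_K$ be the right-angled Coxeter group with one generator $r_\tau$ for each cut, subject to the relations
\[r_\tau^2=1,\qquad r_\tau r_{\tau'}=r_{\tau'}r_\tau\quad\text{whenever }\tau\cap\tau'\neq\varnothing.\]

For an edge $e$ of $K$, set $\rho(e)=\prod_{\tau\ni e}r_\tau$. The factors commute, so the product is well defined and $\rho(e)^2=1$. For an edge path $\gamma=e_1\cdots e_n$, set $\rho(\gamma)=\rho(e_1)\cdots\rho(e_n)$. Suppose that $\gamma$ is the boundary of a triangle. Every cut that contains a side of this triangle contains exactly two of its three sides, so any two such cuts intersect. The generators occurring in $\rho(\gamma)$ thus commute, and each of them occurs twice. Hence $\rho(\gamma)=1$. It follows that $\rho$ induces a homomorphism
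\[\rho\colon G\to W_K.\]

We recall a standard fact.

\begin{lem}\label{l-coxeter}
The group $W_K$ is virtually special.
\end{lem}

\begin{proof}
Let $A$ be the right-angled Artin group with generators $a_\tau$ and the same commutation relations as $W_K$. Let $\varepsilon_\tau$ be the automorphism of $A$ that inverts $a_\tau$ and fixes the other generators. These automorphisms generate a finite abelian group $F$. The assignment $r_\tau\mapsto a_\tau\varepsilon_\tau$ defines a homomorphism $W_K\to A\rtimes F$. It is injective, as it has the left inverse $a_\tau\mapsto r_\tau$, $\varepsilon_\tau\mapsto 1$.
\end{proof}

\subsection{The action on embedded pieces}

The homomorphism $\rho$ depends only on $K$. Nevertheless it governs the lifting of paths to every coloured cover, as long as the lifts stay in embedded pieces.

\begin{prop}\label{p-lifting}
Let $p\colon Y\to K$ be a cover with a colouring. Let $\gamma$ be an edge path in $Y$ from $x$ to $y$, all of whose vertices lie in embedded pieces. If $p(x)=p(y)$ and $\rho(p(\gamma))=1$, then $x=y$.
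\end{prop}

\begin{proof}
For an embedded wall $w$, let $\tau(w)$ be the set of images of the edges of $Y$ that meet $w$. This is a cut. Indeed, a triangle of $K$ with a side in $\tau(w)$ has a lift that meets $w$, and this lift is unique because $p$ is injective on $\widehat w$. The sides that belong to $\tau(w)$ are then the images of the two bichromatic sides of this lift.

Let $P$ be an embedded piece. It contains the interior of every edge that has an endpoint in $P$, and these edges include all those that meet a wall contained in $P$. So for every wall $w\subset P$ and every edge $e$ with an endpoint in $P$, injectivity of $p$ on $P$ gives
\begin{equation}\label{e-cross}
p(e)\in\tau(w)\iff e\text{ meets }w.
\end{equation}
An edge meets at most one wall. Hence distinct walls contained in $P$ have disjoint cuts.

Let $\mathcal E$ be the set of embedded pieces. Given a cut $\tau$, let $r_\tau$ exchange two elements of $\mathcal E$ whenever they contain a common wall $w$ with $\tau(w)=\tau$, and let it fix all other elements of $\mathcal E$. This is a well-defined permutation of order at most $2$, since an embedded piece contains at most one wall with cut $\tau$. If $\tau$ and $\tau'$ are distinct and intersect, then no embedded piece contains both a wall with cut $\tau$ and a wall with cut $\tau'$. In that case $r_\tau$ and $r_{\tau'}$ have disjoint supports, and so they commute. We have therefore defined a right action of $W_K$ on $\mathcal E$.

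Let $e$ be an edge from $u$ to $u'$ with $P(u),P(u')\in\mathcal E$. We claim that $P(u)\cdot\rho(p(e))=P(u')$. If $e$ is monochromatic, then $P(u)=P(u')$ and $e$ meets no wall. By \eqref{e-cross}, every $r_\tau$ with $p(e)\in\tau$ fixes $P(u)$. If $e$ is bichromatic, it meets a unique wall $w$, and $r_{\tau(w)}$ exchanges $P(u)$ and $P(u')$. By \eqref{e-cross} again, all other factors of $\rho(p(e))$ fix both pieces. The claim follows in both cases.

Applying the claim along $\gamma$, we get $P(y)=P(x)\cdot\rho(p(\gamma))=P(x)$. Since $p$ is injective on this piece, $x=y$.
\end{proof}

\begin{cor}\label{c-kernel}
Let $X$ be a faithful $G$-set whose associated cover $Y\to K$ has a tame colouring. Then $\ker\rho$ is locally finite.
\end{cor}

\begin{proof}
Let $D$ be the set of vertices of non-embedded pieces. Let $F\le\ker\rho$ be generated by a finite symmetric set, whose elements are represented by edge loops of length at most $\ell$, where $\ell\ge1$. Let $O\subset X$ be an $F$-orbit with more than one point. Each $x\in O$ is moved by one of the generators. By Proposition \ref{p-lifting}, the lift at $x$ of the corresponding loop visits $D$, so there is $z_x\in D$ at distance at most $\ell$ from $x$. The points $z_x$, $x\in O$, all lie in one $3\ell$-component of $D$. Since $D$ is scattered and $Y^{(1)}$ has bounded degree, $|O|$ is bounded independently of $O$.

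The group $F$ has only finitely many subgroups of any given index. Hence the kernel of its action on $X$ has finite index, and $F$ is finite because the action is faithful.
\end{proof}

\begin{remark}
Suppose that all orbits in $X$ are finite, and that $\Gamma(G,X)$ has asymptotic dimension at most one, uniformly over its components. Then $Y$ has a bounded colouring, and in the proof of Proposition \ref{p-tame} we may take for $Z$ a finite union of components of $Y$ containing all types of pieces. All pieces of $Y_0$ are then embedded, with no assumption on growth. By Proposition \ref{p-lifting}, a finitely presented group with a faithful action of this kind is virtually special.
\end{remark}

\section{The Houghton factor}\label{s-houghton}

Throughout this section $N$ is a locally finite normal subgroup of $G=\pi_1(K,o)$. Our aim is to describe the orbits on which $N$ acts non-trivially.

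\subsection{Rays}

\begin{defin}
An epimorphism $\chi\colon G\to\Z$ is \textbf{strictly ascending} if $\ker\chi$ is not finitely generated, and there are a finitely generated subgroup $B\le G$ and an element $t\in G$ such that
\[\chi(t)=1,\qquad tBt^{-1}\le B,\qquad\ker\chi=\bigcup_{n\ge 0}t^{-n}Bt^n.\]
\end{defin}

The following is well known, see \cite{BNS}. It will be needed only for Theorem \ref{t-special}.

\begin{lem}\label{l-antipodal}
The epimorphisms $\chi$ and $-\chi$ cannot both be strictly ascending.
\end{lem}

\begin{proof}
Suppose that they are, with associated pairs $(B,t)$ and $(B',s)$. The element $k=st$ lies in $\ker\chi$. Replacing $B'$ by $s^{-m}B's^m$ with $m$ large, we may assume that $B'$ contains $B$ and $k$. Then $t^{-1}B't=k^{-1}sB's^{-1}k\le B'$. So $B'$ contains $t^{-n}Bt^n$ for all $n\ge 0$, and $\ker\chi=B'$ is finitely generated, a contradiction.
\end{proof}

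\begin{defin}
A subset $R$ of a $G$-set is a \textbf{ray} if there are a bijection $b\colon R\to\N$ and a strictly ascending epimorphism $\chi\colon G\to\Z$ with the following property: for each $g\in G$, all but finitely many $x\in R$ satisfy $xg\in R$ and $b(xg)=b(x)+\chi(g)$. We call $\chi$ the \textbf{character} of the ray.
\end{defin}

\subsection{The tail of an embedded wall}

\begin{prop}\label{p-tail}
Let $p\colon Y\to K$ be a connected cover with a bounded colouring, and suppose that $N$ acts non-trivially on its fibre $X$. Let $w$ be an embedded wall. Then $Y\setminus w$ has two components, each containing one half of $\widehat w\setminus w$. One of them, denoted $E_w$, has the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{i-homotopy} Every path in $E_w\cup w$ with endpoints in $w$ is homotopic in $Y$, relative to its endpoints, to a path in $w$.
\item\label{i-closed} If a lift of a loop representing an element of $N$ is contained in $E_w$, then this lift is closed.
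\item\label{i-ray} The set $X\cap E_w$ is finite or is a ray.
\end{enumerate}
\end{prop}

We call $E_w$ the \textbf{tail} of $w$.

\begin{proof}
Let $G$ act on the left on the universal cover $\widetilde K$, with base vertex $\tilde o$, and write $Y=H\backslash\widetilde K$. The lift at $k\tilde o$ of a loop representing $g$ ends at $kg\tilde o=(kgk^{-1})k\tilde o$. Since $N$ is normal, the hypothesis means that $N$ is not contained in $H$.

\emph{A tree.} The map $p$ sends $\widehat w$ homeomorphically onto an open subset of $K$. So $p(w)$ is a compact connected graph with an open neighbourhood of the form $p(w)\times(0,1)$. Let $T$ be the associated Bass--Serre tree. Its edges are the components of the preimage of $p(w)$ in $\widetilde K$, and its vertices are the components of the complement of this preimage. The group $G$ acts on $T$ without inversions, and transitively on edges.

The wall $w$ is open and closed in $p^{-1}(p(w))$, so it is the image of a component $\widetilde w$ of the preimage of $p(w)$ in $\widetilde K$. Let $e$ be the corresponding edge of $T$. Its stabiliser $G_e$ is a quotient of $\pi_1(p(w))$, so it is finitely generated. If $g\in G_e$ and $z\in\widetilde w$, then $z$ and $gz$ have the same image in $p(w)$, hence also in $w$. This shows that $G_e\le H$.

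If $N$ fixed an edge of $T$, then by normality it would fix all edges, and we would have $N\le G_e\le H$. So $N$ fixes no edge. On the other hand, each finitely generated subgroup of $N$ is finite and fixes a vertex. Therefore $N$ fixes a vertex or an end of $T$ \cite[\S I.6.5]{Serre}. If $N$ fixes a vertex, this vertex is unique, and we call it $\xi$. Otherwise we let $\xi$ be an end fixed by $N$. It is again unique, since a torsion group fixing two ends fixes the line between them pointwise. In both cases $G$ fixes $\xi$, by normality.

Say that a vertex or an edge lies \emph{below} an edge $f$ if $f$ separates it from $\xi$. Let $v$ be the lower endpoint of $e$, and $v'$ its upper endpoint. Define the depth $b$ on the vertices of $T$ by requiring that $b(v)=0$, and that $b$ increases by $1$ from the upper to the lower endpoint of each edge. There is a homomorphism $\chi\colon G\to\Z$ such that $b(gu)=b(u)+\chi(g)$ for all $g$ and $u$. It vanishes if $\xi$ is a vertex. In any case it vanishes on the torsion group $N$.

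\emph{The tail.} Let $U$ be the component of $\widetilde K\setminus\widetilde w$ that contains $v$. It is the union of the vertices and edges below $e$, viewed as subsets of $\widetilde K$, and its closure is $\overline U=U\cup\widetilde w$. We claim that
\begin{equation}\label{e-disjoint}
\text{if }g\in H\cup\ker\chi\text{ and }g\overline U\cap\overline U\neq\varnothing,\text{ then }g\in G_e.
\end{equation}
Suppose that $g\overline U$ meets $\overline U$ and that $ge\neq e$. Then one of the edges $e,ge$ lies below the other. After replacing $g$ by its inverse if necessary, $ge$ lies below $e$. Thus $\chi(g)>0$, and it remains to exclude that $g\in H$. Since $\chi\ne0$, the point $\xi$ is an end, and the edges $g^{-n}e$, $n\ge 0$, are distinct edges of the geodesic from $v$ to $\xi$. Every element of $\ker\chi$ fixes $\xi$ and preserves depth, so it fixes all but finitely many edges of this geodesic. Hence $N\le\bigcup_n g^{-n}G_eg^n$. If $g$ were in $H$, this would give $N\le H$. This proves \eqref{e-disjoint}.

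Let $E_w$ be the image of $U$ in $Y$, an open connected set. By \eqref{e-disjoint}, the preimage of $E_w\cup w$ in $\widetilde K$ is the disjoint union of the closed sets $h\overline U$, for $hG_e\in H/G_e$. This family is locally finite, because each vertex of $T$, and the collar of each edge of $T$, meets at most one of its members. The preimage of $w$ is the union of the sets $h\widetilde w$. It follows that $E_w$ is disjoint from $w$ and that $E_w\cup w$ is closed, so $E_w$ is a component of $Y\setminus w$. The collar of $\widetilde w$ meets no member of the family other than $\overline U$, so $E_w$ contains exactly one half of $\widehat w\setminus w$. Since $Y$ is connected, $Y\setminus w$ has exactly one other component, which contains the other half.

\emph{Proof of \ref{i-homotopy}.} Such a path lifts to a path in $\overline U$ with both endpoints in $\widetilde w$. It suffices to note that $\widetilde w$ is path-connected and $\widetilde K$ is simply connected.

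\emph{Proof of \ref{i-closed}.} Suppose that the loop represents $a\in N$. Its lift in $E_w$ lifts further to a path in $U$ from a point $k\tilde o$ to $(kak^{-1})k\tilde o$. As $kak^{-1}\in\ker\chi$, we have $kak^{-1}\in G_e\le H$ by \eqref{e-disjoint}. So the two endpoints have the same image in $Y$.

\emph{Proof of \ref{i-ray}.} Define the depth of a point of $G\tilde o$ as the depth of the vertex of $T$ that contains it. By \eqref{e-disjoint}, for two points of $G\tilde o\cap U$ the following are equivalent: they have the same image in $Y$; they lie in the same $G_e$-orbit; they have the same depth. So depth induces an injection $b\colon X\cap E_w\to\N$. If $\xi$ is a vertex, then depth is constant on $G\tilde o$, and $X\cap E_w$ has at most one point.

Suppose that $\xi$ is an end. Every vertex of $T$ is then the lower endpoint of an edge, so $G$ is transitive on vertices, and every vertex contains a point of $G\tilde o$. Choose $t\in G$ with $tv'=v$. Then $\chi(t)=1$, and $te$ lies below $e$. For $n\ge 0$ the vertex $t^nv$ lies below $e$ and has depth $n$. Hence $b\colon X\cap E_w\to\N$ is a bijection. Given $g\in G$, fix an edge loop representing it. Only finitely many of its lifts meet the compact set $w$. Any other lift that starts at a point $x\in X\cap E_w$ stays in $E_w$, and lifts further to a path in $U$ from some $k\tilde o$ to $(kgk^{-1})k\tilde o$. For such $x$ we have $xg\in E_w$ and $b(xg)=b(x)+\chi(g)$.

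It remains to see that $\chi$ is strictly ascending. An element of $G$ that fixes $te$ also fixes $e$, so $tG_et^{-1}\le G_e$. The edges of the geodesic from $v$ to $\xi$ are the $t^{-n}e$, $n\ge 0$, so $\ker\chi=\bigcup_n t^{-n}G_et^n$. Finally, if $\ker\chi$ were finitely generated, it would fix one of these edges, and so would $N$.
\end{proof}

\subsection{The orbits on which $N$ acts}

\begin{prop}\label{p-orbits}
Let $X$ be a $G$-set whose associated cover $Y\to K$ has a tame colouring. Then the $G$-orbits in $X$ on which $N$ acts non-trivially fall into finitely many isomorphism classes of $G$-sets. Each of them is the disjoint union of a finite set and finitely many rays.
\end{prop}

\begin{proof}
Delete from the dual graph $\Delta$ the edges that are embedded walls, and call the components of the remaining graph \emph{blocks}. By the vertices of a block we mean the vertices of $Y$ lying in its pieces. Both pieces containing a non-embedded wall are non-embedded. So a block either consists of a single piece, or its vertices form a connected subset of $Y^{(1)}$ made of vertices of non-embedded pieces. Since the colouring is tame, there is a constant $M$ such that every block has at most $M$ vertices.

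Let $O$ be an orbit on which $N$ acts non-trivially, and let $Y'$ be the corresponding component of $Y$. We apply Proposition \ref{p-tail} to $Y'$. Let $w$ be an embedded wall of $Y'$. The endpoints of an edge that meets $w$ lie in different components of $Y'\setminus w$, so they cannot be joined by an edge path avoiding $w$. Hence $w$ lies on no cycle of $\Delta$. Collapsing each block in the dual graph of $Y'$ to a point, we therefore obtain a locally finite tree $\Lambda$, whose edges are the embedded walls of $Y'$. Orient each edge $w$ of $\Lambda$ towards its tail. A vertex of $Y'$ lies in $E_w$ if and only if its block lies on the terminal side of $w$ in $\Lambda$. An edge path whose vertices all lie in $E_w$ is contained in $E_w$.

We claim that some block of $Y'$ has no incoming edge. Otherwise, following incoming edges backwards, we find an infinite geodesic in $\Lambda$ whose edges $w_0,w_1,\ldots$ all point towards its origin. Any given block lies on the terminal side of $w_n$ for all large $n$. So every finite edge path of $Y'$ is contained in some tail. By Proposition \ref{p-tail}\ref{i-closed}, the group $N$ then acts trivially on $O$, a contradiction.

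Let $\beta$ be a block with no incoming edge, and let $w_1,\ldots,w_k$ be the edges of $\Lambda$ at $\beta$. The vertices of $Y'$ are partitioned into those of $\beta$ and those of $E_{w_1},\ldots,E_{w_k}$. By Proposition \ref{p-tail}\ref{i-ray}, the orbit $O$ is the disjoint union of a finite set and finitely many rays.

Let $L$ be the union of the closed stars of the vertices of $\beta$. It is a connected subcomplex containing $w_1,\ldots,w_k$, and its size is bounded in terms of $M$ and $K$. An edge loop of $Y'$ based at a vertex of $\beta$ is a concatenation of paths in $L$, and of paths in some $E_{w_i}\cup w_i$ with endpoints in $w_i$. By Proposition \ref{p-tail}\ref{i-homotopy}, the map $\pi_1(L)\to\pi_1(Y')$ is surjective. So the conjugacy class of the point stabilisers of $O$ is determined by the simplicial map $L\to K$. There are only finitely many such maps up to isomorphism.
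\end{proof}

\section{Proofs of the main results}\label{s-proofs}

\subsection{The proof of Theorem \ref{t-main}}

The following statement collects what has been proved so far.

\begin{prop}\label{p-structure}
Let $G$ be a finitely presented group with a faithful action of subquadratic growth. Then there are a finite index normal subgroup $G_0$ of $G$, a homomorphism $\rho\colon G_0\to W$ to a virtually special group, and a possibly empty $G_0$-set $\Omega$ with finitely many orbits, such that:
\begin{enumerate}[label=(\alph*)]
\item the group $N=\ker\rho$ is locally finite;
\item $N$ acts faithfully on $\Omega$, and non-trivially on each $G_0$-orbit in $\Omega$;
\item each $G_0$-orbit in $\Omega$ is the disjoint union of a finite set and finitely many rays.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X$ be a faithful $G$-set of subquadratic growth, and let $G_0=\pi_1(K_0)$ be given by Proposition \ref{p-tame}. Let $\rho\colon G_0\to W=W_{K_0}$ be the homomorphism of Section \ref{s-coxeter}. The group $W$ is virtually special by Lemma \ref{l-coxeter}, and $N$ is locally finite by Corollary \ref{c-kernel}. Among the $G_0$-orbits in $X$ on which $N$ acts non-trivially, pick one in each isomorphism class, and let $\Omega$ be their union. Since $N$ acts faithfully on $X$, it acts faithfully on $\Omega$. The other assertions follow from Proposition \ref{p-orbits}.
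\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
The implications \ref{m-wob}$\Rightarrow$\ref{m-lin}$\Rightarrow$\ref{m-sub} are clear.

Assume \ref{m-sub}, and apply Proposition \ref{p-structure}. The homomorphism $G_0\to W\times\Sym(\Omega)$ is injective. Write $\Omega=F\sqcup R_1\sqcup\cdots\sqcup R_{r-1}$, with $F$ finite and each $R_i$ a ray. Adding countably many fixed points to $F$, we turn it into an $r$-th copy of $\N$, on which every element of $G_0$ is eventually the identity. The action of $G_0$ is now given by a homomorphism to $H_r$. So $G_0$ embeds in $W\times H_r$, and \ref{m-emb} follows.

Assume \ref{m-emb}. The bijection $\{1,\ldots,k\}\times\Z\to\Z$, $(i,n)\mapsto kn+i$, shows that $\Wob(\Z)$ contains $H_k$ and $\Wob(\Z)^k\rtimes\Sym(k)$ for every $k$. A group with a subgroup $L$ of index $k$ embeds in $L^k\rtimes\Sym(k)$. So the class of groups that embed in $\Wob(\Z)$ contains the Houghton groups, and is closed under finite direct products and finite index overgroups. It also contains $\Fsf(\sigma)$, which acts faithfully and with bounded displacement on any dense $\sigma$-orbit. By \cite{Salo} it therefore contains all right-angled Artin groups. This gives \ref{m-wob}.
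\end{proof}

\subsection{The proof of Theorem \ref{t-special}}

We use Neumann's separation lemma \cite{Neumann}: if a group $L$ acts on a set without finite orbits, then for all finite subsets $F,F'$ there is $h\in L$ with $Fh\cap F'=\varnothing$.

\begin{proof}[Proof of Theorem \ref{t-special}]
Right-angled Artin groups are residually finite and torsion-free, so \ref{s-vs} implies \ref{s-rf} and \ref{s-tf}. Clearly \ref{s-tf} implies \ref{s-lf}. It remains to show that if $G$ is not virtually special, then both \ref{s-rf} and \ref{s-lf} fail.

Take $G_0,N,\Omega$ as in Proposition \ref{p-structure}. If $\Omega$ were finite, the kernel of the action of $G_0$ on $\Omega$ would be a finite index subgroup of $G$ that embeds in $W$, and $G$ would be virtually special. So $\Omega$ contains an infinite orbit $O$. The characters of the rays vanish on $N$ and on the commutator subgroup $G_0'$ of $G_0$. Hence all elements of these two subgroups have finite support in $\Omega$.

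The group $N$ is normal in $G_0$ and acts non-trivially on $O$, so it has no fixed point in $O$. As its elements have finite support, $N$ is infinite. The largest locally finite normal subgroup of $G_0$ contains $N$, and it is normal in $G$ because it is characteristic in $G_0$. So \ref{s-lf} fails.

Suppose for a contradiction that $G$ is residually finite. Let $M$ be the subgroup of $G_0'$ that fixes pointwise all finite $G_0$-orbits in $\Omega$. It has finite index in $G_0'$. We claim that $M$ centralises $N$. Let $m\in M$ and $a\in N$, and let $L$ be a finite index normal subgroup of $G_0$. The support of $m$ lies in the union of the infinite $G_0$-orbits, where $L$ has no finite orbit. By Neumann's lemma there is $h\in L$ such that $h^{-1}mh$ and $a$ have disjoint supports in $\Omega$. Then $[a,h^{-1}mh]$ is an element of $N$ that acts trivially on $\Omega$, so it is trivial. Thus $[a,m]\in L$. Since $L$ is arbitrary, $[a,m]=1$, as claimed.

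Choose $a\in N$ acting non-trivially on $O$. By the claim, $M$ preserves the non-empty finite set $\supp(a)\cap O$. So $G_0'$ has a finite orbit in $O$, and by normality all its orbits in $O$ are finite. The set $Q$ of these orbits is infinite, and it is a transitive $G_0/G_0'$-set. We may thus regard $Q$ as an abelian quotient group of $G_0$. Its word growth is at most $\vol_{G_0,O}$, which is linear, so $Q$ has torsion-free rank one.

Let $\chi_1,\ldots,\chi_k$, with $k\ge 1$, be the characters of the rays in the decomposition of $O$. An element $g$ with $\chi_i(g)\neq 0$ has an infinite orbit in $O$, so its image in $Q$ is non-trivial. Hence each $\chi_i$ factors through an epimorphism $Q\to\Z$, and therefore $\chi_i=\pm\chi_1$. On the other hand $\chi_1+\cdots+\chi_k=0$, because $G_0$ acts on $O$ by permutations. So both $\chi_1$ and $-\chi_1$ are characters of rays. This contradicts Lemma \ref{l-antipodal}.
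\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{c-free}]
Let $G$ be finitely presented and not virtually special, and let $h\in H$ be non-trivial. The subgroup $L=G\ast\langle h\rangle$ of $G\ast H$ is finitely presented and not virtually special. A non-trivial torsion element of $L$ has a conjugate in one of the two factors, and the commutator of this conjugate with a non-trivial element of the other factor has infinite order. So $L$ has no non-trivial locally finite normal subgroup. By Theorem \ref{t-special}, it has no faithful action of subquadratic growth. Since $\vol_{L,X}\preccurlyeq\vol_{G\ast H,X}$ for every $(G\ast H)$-set $X$, the same is true of $G\ast H$.

For the second assertion, it remains to see that $G\ast H$ is virtually special when $G$ and $H$ are. Choose finite index normal subgroups $G_0\le G$ and $H_0\le H$ that embed in right-angled Artin groups. By Kurosh's theorem, the kernel of $G\ast H\to G/G_0\times H/H_0$ is a free product of finitely many copies of $G_0$, $H_0$ and $\Z$. It therefore embeds in a right-angled Artin group.
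\end{proof}

\begin{proof}[Proof of Corollary \ref{c-shift}]
The group $\Fsf(\sigma)$ embeds in $\Wob(\Z)$. It is residually finite, since it preserves each periodic orbit and periodic points are dense. By Theorem \ref{t-special}, its finitely presented subgroups are virtually special. Conversely, the class of groups that embed in $\Fsf(\sigma)$ contains all right-angled Artin groups and is closed under finite index overgroups \cite{Salo}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-examples}]
Finitely generated subgroups of $A\times H_r$ have solvable word problem, and virtually special groups are linear over $\Z$. So (i) follows from Theorems \ref{t-main} and \ref{t-special}. Hyperbolic groups are finitely presented and their torsion subgroups are finite, which gives (ii). The fundamental group of a closed aspherical $3$-manifold is finitely presented and torsion-free. By work of Agol, Liu, Przytycki and Wise, it is virtually special if and only if the manifold has a Riemannian metric of non-positive curvature \cite[Corollary 1.4]{PW}. This gives (iii).
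\end{proof}

\end{document}
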